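\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Finiteness of relative equilibria for any number of masses or vortices around a large central object}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given any number of bodies with arbitrary positive masses, and one more body of sufficiently large mass, we prove that there are only finitely many relative equilibria. Thus Smale's sixth problem has a positive answer in this case, with no genericity condition on the masses. In particular, this holds for the masses of Maxwell's ring. The result is valid for all forces $r^{-\alpha}$ with $\alpha\geq1$, and for point vortices we give an explicit bound for the central circulation. The main step is a maximum principle, which shows that every solution of the limiting coorbital problem is isolated among the complex solutions.

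Keywords: relative equilibrium, $(n+1)$-body, $(n+1)$-vortex, coorbital problem, finiteness.

MSC 70F10, 70F15, 76B47, 32C25
\end{abstract}

\section{Introduction}

Let $n$ satellites, masses or point vortices, rotate rigidly in a plane together with a central object, whose mass or circulation $\mu$ is a parameter. Identical satellites may form a regular polygon, as in Maxwell's model of the rings of Saturn. Other relative equilibria bifurcate from this polygon \cite{MeSc88}, and Garc\'{\i}a-Azpeitia and Ize \cite{GaIz11} proved that they form global continua. Degree theory does not tell whether these continua are curves, nor whether a single value of $\mu$ may carry infinitely many solutions. For positive masses, this is the finiteness question of Chazy and Wintner, the sixth problem in Smale's list \cite{Sm98,ACS12}.

The aim of this paper is to answer the question, for every $n$, when $\mu$ is large. We prove that \emph{for any positive masses $m_{1},\dots,m_{n}$ of the satellites, the number of relative equilibria is finite for all sufficiently large $\mu$} (Theorem \ref{ThMain}). The threshold is uniform when the ratios $m_{j}/m_{k}$ stay bounded, and it is explicit for vortices (Theorem \ref{ThVortex}). We also prove finiteness, for all positive masses, in the limit $\mu=\infty$, known as the coorbital problem (Theorem \ref{ThRing}).

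Finiteness for all positive masses has been established only for a few bodies. Hampton and Moeckel \cite{HaMo06} proved it for four. Albouy and Kaloshin \cite{AlKa12} proved it for five, outside a set of masses of codimension two, and the remaining five-body masses are the subject of the recent preprints \cite{To26,LiLi26,ChTo26}. Four and five vortices are treated in \cite{HaMo09,YuZh21}. With a negative mass there may be a continuum \cite{Ro99}. For an arbitrary number of objects, Xia \cite{Xi91} counted the solutions for certain open sets of masses of very different sizes, and Xue \cite{Xu26} obtained finiteness for generic circulations. Neither result applies to identical satellites.

The equations are given below. Section two studies the two problems which appear as $\mu\rightarrow\infty$, and Section three contains the finiteness theorem. In Section four we give a second, quantitative, proof for vortices. The last section returns to the branches of \cite{GaIz11}.

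The closest works are those of Hall \cite{Ha88}, Xia \cite{Xi91} and Moeckel \cite{Mo97}, to whom the limit problems and the rescaling of clusters of small masses are due. The coorbital problem is studied in \cite{SaYo88,CLN94,AlFu09,HuMe26}, mostly for few or for very many identical satellites, and in \cite{BHW12} for vortices. The usual way back from the limit is the implicit function theorem. It cannot give finiteness for all masses, because the coorbital problem has degenerate solutions, already for three satellites \cite{CCLM15}. We replace nondegeneracy by isolation in the complex domain, a property which is stable under perturbation and which turns out to hold always. The idea of following a continuum into the complex domain, and of looking there for bounded functions, comes from \cite{HaMo06,AlKa12}. In contrast with those papers, we shall not need to classify the complex collisions.

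\subsection{$(n+1)$-vortex and $(n+1)$-body problems}

Let $n\geq2$, let $m_{0}=\mu$ and $m_{1},\dots,m_{n}$ be positive, and set $K(x)=x/|x|^{\alpha+1}$, with $\alpha\geq1$. We identify $\mathbb{R}^{2}$ with $\mathbb{C}$. A relative equilibrium consists of distinct points $x_{0},\dots,x_{n}$ such that, for some $\omega$,
\begin{equation}
\omega x_{j}=\sum_{k=0\,(k\neq j)}^{n}m_{k}K(x_{j}-x_{k}),\qquad j=0,\dots,n.\label{EqRE}
\end{equation}
Vortices correspond to $\alpha=1$ and Newtonian bodies to $\alpha=2$. We call the $m_{j}$ masses in every case. Relative equilibria are counted up to rotations and dilations.

\subsection{General problem}

The scalar product of (\ref{EqRE}) with $m_{j}x_{j}$, summed over $j$, shows that $\omega>0$. Hence $\sum m_{j}x_{j}=0$, and we may fix the dilation by taking $\omega=\mu$. From now on the indices run from $1$ to $n$. Set
\[
\varepsilon=1/\mu,\qquad M=\sum_{j}m_{j},\qquad q_{j}=x_{j}-x_{0},\qquad c=\frac{1}{1+\varepsilon M}\sum_{j}m_{j}q_{j}.
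\]
Then $x_{0}=-\varepsilon c$, the equation for $x_{0}$ follows from the others, and (\ref{EqRE}) becomes
\begin{equation}
G(q_{j})=\varepsilon\sum_{k\neq j}m_{k}K(q_{j}-q_{k})+\varepsilon c,\qquad\text{with }G(q)=q-K(q).\label{EqQ}
\end{equation}
Let $\phi(r)=r^{1-\alpha}/(\alpha-1)$ for $\alpha>1$, let $\phi(r)=-\log r$ for $\alpha=1$, and put $P(r)=r^{2}/2+\phi(r)$. The solutions of (\ref{EqQ}) are the critical points of
\begin{equation}
V(q)=\sum_{j}m_{j}P(|q_{j}|)+\varepsilon\sum_{j<k}m_{j}m_{k}\phi(|q_{j}-q_{k}|)-\frac{\varepsilon}{2(1+\varepsilon M)}\Big|\sum_{j}m_{j}q_{j}\Big|^{2}.\label{EqV}
\end{equation}
Note that $P^{\prime}(1)=0$ and $P^{\prime\prime}(1)=\alpha+1$.

\section{Limit problems}

We shall see that, for small $\varepsilon$, the satellites gather in groups near the unit circle. One limit problem gives the positions of the groups, and another one gives the shape of each group.

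We use two standard facts on the zero set of a holomorphic map, see \cite{Ch89}. A compact analytic subset of an open set of $\mathbb{C}^{N}$ is finite. Also, if a zero is not isolated, then it is the center of a nonconstant holomorphic disc of zeros.

\begin{lemma}
\label{LeIso}Let $f_{\nu}$ be holomorphic maps which converge to $f$, uniformly on a neighborhood of $y\in\mathbb{C}^{N}$. If $y_{\nu}\rightarrow y$ and $y_{\nu}$ is a non-isolated zero of $f_{\nu}$, then $y$ is a non-isolated zero of $f$.
\end{lemma}

\begin{proof}
We have $f(y)=0$. If this zero is isolated, then $f$ does not vanish on the boundary of a small ball centered at $y$, and neither does $f_{\nu}$ for large $\nu$. The zeros of $f_{\nu}$ in the ball form then a compact analytic set. This set is finite and contains $y_{\nu}$, a contradiction.
\end{proof}

The lemma is false for real zeros, as one sees with $y_{1}^{2}+y_{2}^{2}-1/\nu$. For this reason, the finiteness of the real limit problem would not be enough for our purpose.

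\subsection{The ring}

Place positive masses $M_{1},\dots,M_{\ell}$, with sum $M$, at distinct points $z_{a}=e^{i\theta_{a}}$, with $\theta_{1}=0$. The coorbital configurations are the critical points of
\[
W(\theta)=U(\theta)-\tfrac{1}{2}H^{+}H^{-},
\]
where
\[
U(\theta)=\sum_{a<b}M_{a}M_{b}\phi(|z_{a}-z_{b}|)\qquad\text{and}\qquad H^{\pm}=\sum_{a}M_{a}z_{a}^{\pm1}.
\]
The squared distances are $R_{ab}(z)=-(z_{a}-z_{b})^{2}/(z_{a}z_{b})$. With $\rho_{ab}=R_{ab}^{-(\alpha+1)/2}$, the equation $\partial W/\partial\theta_{a}=0$ reads
\begin{equation}
z_{a}H^{-}-\frac{H^{+}}{z_{a}}=\sum_{b\neq a}M_{b}F_{ab},\qquad F_{ab}=\rho_{ab}\Big(\frac{z_{a}}{z_{b}}-\frac{z_{b}}{z_{a}}\Big).\label{EqRing}
\end{equation}
The right hand side is a constant multiple of $\partial U/\partial\theta_{a}$. By the invariance under rotations, the equation for $a=1$ follows from the others. For complex angles the $\rho_{ab}$ are multivalued, and it is convenient to leave their arguments free.

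\begin{definition}
Let $\mathcal{Z}$ be the set of solutions $(z,\rho)$ of (\ref{EqRing}) such that $z_{1}=1$, the $z_{a}\in\mathbb{C}$ are nonzero and distinct, and the complex numbers $\rho_{ab}=\rho_{ba}$ satisfy $|\rho_{ab}|=|R_{ab}(z)|^{-(\alpha+1)/2}$.

The local system at $(z,\rho)\in\mathcal{Z}$ is the holomorphic system, for $\zeta$ near $z$ with $\zeta_{1}=1$, obtained from (\ref{EqRing}) on replacing $z$ by $\zeta$ and $\rho_{ab}$ by
\[
\rho_{ab}\left(R_{ab}(\zeta)/R_{ab}(z)\right)^{-(\alpha+1)/2},
\]
with the principal branch of the power. Let $\mathcal{N}$ be the set of points $(z,\rho)\in\mathcal{Z}$ for which $z$ is a non-isolated solution of the local system.
\end{definition}

By Lemma \ref{LeIso}, the set $\mathcal{N}$ is closed in $\mathcal{Z}$. The solutions of a local system which are close to $z$ define points of $\mathcal{Z}$ with the same local system. Hence each point of $\mathcal{N}$ is the center of a holomorphic disc, contained in $\mathcal{N}$, on which $z$ is not constant. The map $z_{a}\mapsto1/z_{a}$ preserves $\mathcal{Z}$ and $\mathcal{N}$, and exchanges $H^{+}$ with $H^{-}$.

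The terms $F_{ab}$ may be unbounded on $\mathcal{Z}$. However, they cancel in the total force on a cluster, and this gives the basic estimate.

\begin{proposition}
\label{PrBound}On $\mathcal{Z}$, the functions $z_{a}H^{-}$ and $H^{+}/z_{a}$ are bounded in modulus by $C=4M(1+(2\ell)^{\alpha})$.
\end{proposition}

\begin{proof}
These functions and the equations do not change if all the $z_{a}$ are multiplied by the same number. So, dropping the condition $z_{1}=1$, we may assume that $|z_{a}|\leq1$ for all $a$ and that one of the points is equal to $1$. The other $\ell-1$ points leave empty one of the annuli
\[
k/(2\ell)<|z-1|\leq(k+1)/(2\ell),\qquad k=0,\dots,\ell-1.
\]
For this $k$, let $S=\{a:|z_{a}-1|\leq k/(2\ell)\}$, and let $M_{S}>0$ be the mass of $S$. For $a\in S$ and $b\notin S$ we have $|z_{a}-z_{b}|\geq1/(2\ell)$. Since $\alpha\geq1$, it follows that
\[
|F_{ab}|=\frac{|z_{a}+z_{b}|\,|z_{a}z_{b}|^{(\alpha-1)/2}}{|z_{a}-z_{b}|^{\alpha}}\leq2(2\ell)^{\alpha}.
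\]
Multiply (\ref{EqRing}) by $M_{a}$ and sum over $S$. As $F_{ab}=-F_{ba}$, we get
\[
H^{-}\sum_{a\in S}M_{a}z_{a}=H^{+}\sum_{a\in S}\frac{M_{a}}{z_{a}}+\sum_{a\in S,\,b\notin S}M_{a}M_{b}F_{ab}.
\]
Now, $|H^{+}|\leq M$, and $\operatorname{Re}z_{a}\geq1/2$ for $a\in S$. Therefore
\[
|H^{-}|M_{S}/2\leq2MM_{S}+2(2\ell)^{\alpha}MM_{S},
\]
and $|z_{a}H^{-}|\leq|H^{-}|\leq C$ for all $a$. The other bound follows from the symmetry $z_{a}\mapsto1/z_{a}$.
\end{proof}

\begin{proposition}
\label{PrZero}On $\mathcal{N}$ we have $H^{+}=H^{-}=0$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to consider $H^{-}$. The function
\[
\Phi(z)=\prod_{a}\left(z_{a}H^{-}\right)\prod_{a<b}\left(z_{a}H^{-}-z_{b}H^{-}\right)
\]
vanishes at a point of $\mathcal{Z}$ only if $H^{-}$ does. Its factors are bounded by $2C$. Hence, on the part of $\mathcal{Z}$ where $|\Phi|\geq t>0$, each factor is also bounded away from zero. One of the factors is $H^{-}$, because $z_{1}=1$. Thus the $z_{a}$ are bounded there, and stay away from zero and from each other. This part of $\mathcal{Z}$ is therefore compact.

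Suppose that $\Phi$ is not identically zero on $\mathcal{N}$. Since $\mathcal{N}$ is closed, the maximum of $|\Phi|$ on $\mathcal{N}$ is attained on a nonempty compact set $\mathcal{N}_{0}$. Choose a point of $\mathcal{N}_{0}$ where $\sum|z_{a}|^{2}$ is largest, and a holomorphic disc in $\mathcal{N}$, centered at this point, on which $z$ is not constant. By the maximum principle, $\Phi$ is constant on the disc, so the disc lies in $\mathcal{N}_{0}$. Then $\sum|z_{a}|^{2}$ has a maximum at the center of the disc. This forces every $z_{a}$ to be constant, a contradiction.
\end{proof}

\begin{theorem}
\label{ThRing}For any positive masses $M_{1},\dots,M_{\ell}$ and any $\alpha\geq1$, each real critical point of $W$ is an isolated zero of $\nabla W$ in $\mathbb{C}^{\ell-1}$. Moreover, the number of real critical points, modulo $2\pi$, is finite.
\end{theorem}

\begin{proof}
A real critical point which is not isolated in $\mathbb{C}^{\ell-1}$ defines a point of $\mathcal{N}$. By Proposition \ref{PrZero} and (\ref{EqRing}), we have then $\nabla U=0$ on a nonconstant holomorphic disc through it. But the function $\psi(t)=\phi(2\sin(t/2))$ satisfies
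\[
\psi^{\prime\prime}(t)=\frac{\sin^{2}(t/2)+\alpha\cos^{2}(t/2)}{(2\sin(t/2))^{\alpha+1}}>0\qquad\text{for }0<t<2\pi.
\]
Hence, at a real point with angles in $[0,2\pi)$, the Hessian of $U$,
\[
\sum_{a<b}M_{a}M_{b}\,\psi^{\prime\prime}(|\theta_{a}-\theta_{b}|)(\dot{\theta}_{a}-\dot{\theta}_{b})^{2},
\]
is positive definite on $\dot{\theta}_{1}=0$. By the inverse function theorem, $\nabla U$ is injective on a complex neighborhood of that point, which contradicts the existence of the disc.

It remains to see that the real critical points do not accumulate at a collision. Suppose that several points $z_{a}$ have the same limit, and consider the equation (\ref{EqRing}) for the one among them with the smallest angle. The terms $F_{ab}/i$ due to the other colliding points are real, have the same sign and are unbounded, while all the remaining terms are bounded. This is impossible. The real critical set is thus compact and discrete.
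\end{proof}

The convexity of $U$ is the property used in \cite{CHR14} for co-circular configurations with the center of mass at the center of the circle.

\subsection{Radial rows}

Let $S$ be a group of satellites, one of which is marked. Consider distinct points $(\xi_{j},\eta_{j})\in\mathbb{R}^{2}$, for $j\in S$, with $\eta_{j}=0$ for the marked satellite. If $s_{jk}$ are their mutual distances, the potential of Hill's problem is
\[
E_{S}(\xi,\eta)=\frac{\alpha+1}{2}\sum_{j\in S}m_{j}\xi_{j}^{2}+\sum_{j,k\in S,\,j<k}m_{j}m_{k}\phi(s_{jk}).
\]

\begin{proposition}
\label{PrRow}The critical points of $E_{S}$ have $\eta=0$ and are nondegenerate. There is exactly one for each ordering of the $\xi_{j}$.
\end{proposition}

\begin{proof}
Since $E_{S}$ is invariant under translations in $\eta$, a critical point satisfies $\sum_{k\neq j}m_{k}(\eta_{j}-\eta_{k})/s_{jk}^{\alpha+1}=0$ for all $j\in S$. The equation for the largest $\eta_{j}$ shows that all the $\eta_{j}$ are equal, hence zero. At $\eta=0$ the Hessian is
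\[
(\alpha+1)\sum_{j}m_{j}\dot{\xi}_{j}^{2}+\sum_{j<k}m_{j}m_{k}\frac{\alpha(\dot{\xi}_{j}-\dot{\xi}_{k})^{2}-(\dot{\eta}_{j}-\dot{\eta}_{k})^{2}}{|\xi_{j}-\xi_{k}|^{\alpha+1}}.
\]
It is positive definite in $\dot{\xi}$ and negative definite in $\dot{\eta}$. Finally, for a given ordering, $E_{S}(\xi,0)$ is strictly convex and tends to $+\infty$ at collisions and at infinity.
\end{proof}

\section{Finiteness theorem}

In this section $n$, $\alpha$ and $\kappa\geq1$ are fixed, and $1\leq m_{j}\leq\kappa$. This normalization only bounds the ratios $m_{j}/m_{k}$, since a common factor in all the masses does not change the relative equilibria. We set
\[
\delta=\varepsilon^{1/(\alpha+1)}.
\]

\subsection{Location of the satellites}

First we show that the two limit problems account for all the real solutions.

\begin{proposition}
\label{PrLoc}Any sequence of solutions of (\ref{EqQ}) with $\varepsilon\rightarrow0$ has a subsequence along which the masses converge and

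\begin{description}
\item[(a)] $|q_{j}|=1+O(\delta)$ for every $j$;

\item[(b)] for $j\neq k$, either $|q_{j}-q_{k}|$ or $|q_{j}-q_{k}|/\delta$ has a finite positive limit.
\end{description}
\end{proposition}

\begin{proof}
We may assume that the masses converge, and that all the ratios between the numbers $1$, $\delta$, $|q_{j}|$ and $|q_{j}-q_{k}|$ converge in $[0,\infty]$. The indices chosen below may be taken constant along the sequence. For a set $T$ of satellites, of mass $M_{T}$, the equations give
\begin{equation}
\sum_{j\in T}m_{j}G(q_{j})=\varepsilon\sum_{j\in T,\,k\notin T}m_{j}m_{k}K(q_{j}-q_{k})+\varepsilon M_{T}c.\label{EqSum}
\end{equation}

Suppose that the largest norm, $r=|q_{h}|$, tends to infinity, and take $T=\{j:|q_{j}-q_{h}|=o(r)\}$. The left hand side of (\ref{EqSum}) has norm $M_{T}r(1+o(1))$ and the right hand side is $O(\varepsilon r)$, which is impossible. Thus the $q_{j}$ and $c$ are bounded. If some $r=|q_{h}|$ tends to zero, the same choice of $T$ gives $M_{T}r^{-\alpha}(1+o(1))=O(\varepsilon r^{-\alpha})$, again impossible. Hence the satellites stay in a compact annulus, where $G$ is Lipschitz.

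Now, for any $h$, take $T=\{j:|q_{j}-q_{h}|=O(\delta)\}$. Since $\varepsilon\delta^{-\alpha}=\delta$, equation (\ref{EqSum}) gives $G(q_{h})=O(\delta)$. As $|r-r^{-\alpha}|\geq|r-1|$ for $r>0$, this proves (a).

Next, let $d=|q_{h}-q_{h^{\prime}}|$ be the smallest mutual distance. We argue as in Shub's lemma \cite{Sh71}. Let $T=\{j:|q_{j}-q_{h}|=O(d)\}$, with center of mass $b$. Take the scalar product of (\ref{EqQ}) with $m_{j}(q_{j}-b)$ and sum over $T$. The constant vectors $G(q_{h})$ and $c$ contribute nothing, so that
\[
O(d^{2})=\varepsilon\sum_{j,k\in T,\,j<k}m_{j}m_{k}|q_{j}-q_{k}|^{1-\alpha}+o(\varepsilon d^{1-\alpha})\geq\varepsilon d^{1-\alpha}(1+o(1)).
\]
Therefore $\delta=O(d)$.

It remains to exclude distances which tend to zero more slowly than $\delta$. Let $S$ be a maximal set of satellites whose mutual distances tend to zero. Choose their polar angles $\vartheta_{j}$ close to each other, and let $\vartheta_{h}$ be the smallest. Suppose that $T=\{j:|q_{j}-q_{h}|=O(\delta)\}$ is not the whole of $S$. For $j\in T$ and $k\in S\setminus T$ we have $|q_{j}-q_{k}|/\delta\rightarrow\infty$ and $\vartheta_{k}-\vartheta_{j}\geq-O(\delta)$. Then (a) implies that
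\[
(\vartheta_{k}-\vartheta_{j})/|q_{j}-q_{k}|\rightarrow1.
\]
Take the exterior product of (\ref{EqQ}) with $m_{j}q_{j}$ and sum over $T$. The radial field $G$ and the pairs inside $T$ contribute nothing. After dividing by $\varepsilon$, we obtain
\[
\sum_{j\in T,\,k\in S\setminus T}m_{j}m_{k}|q_{j}||q_{k}|\frac{\sin(\vartheta_{k}-\vartheta_{j})}{|q_{j}-q_{k}|^{\alpha+1}}=O(1).
\]
Every term of this sum tends to $+\infty$. This contradiction proves (b).
\end{proof}

\subsection{Rescaled equations}

Let $S_{1},\dots,S_{\ell}$ be a partition of the satellites, with one marked satellite in each group. We introduce the coordinates $y=(\xi,\eta,\theta)\in\mathbb{R}^{2n-1}$ by
\begin{equation}
q_{j}=(1+\delta\xi_{j})e^{i(\theta_{a}+\delta\eta_{j})}\qquad\text{for }j\in S_{a},\label{EqCoord}
\end{equation}
where $\theta_{1}=0$, and $\eta_{j}=0$ for the marked satellites. These are local coordinates for the configurations modulo rotations. We say that $y$ is separated if the $e^{i\theta_{a}}$ are distinct and, within each group, the points $(\xi_{j},\eta_{j})$ are distinct. The relative equilibria are the zeros of
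\[
f_{\varepsilon}(y)=\left(\delta^{-2}\nabla_{\xi,\eta}V,\ \varepsilon^{-1}\nabla_{\theta}V\right).
\]

\begin{proposition}
\label{PrConv}Let $y^{0}$ be separated. If $\varepsilon\rightarrow0$ and the masses converge, then the maps $f_{\varepsilon}$ extend holomorphically to a fixed complex neighborhood of $y^{0}$, where they converge uniformly to
\[
f_{0}=(\nabla E_{S_{1}},\dots,\nabla E_{S_{\ell}},\nabla W),\qquad\text{with }M_{a}=\sum_{j\in S_{a}}m_{j}.
\]
Moreover, each real separated zero of $f_{0}$ is isolated in $\mathbb{C}^{2n-1}$.
\end{proposition}

\begin{proof}
For $j$ and $k$ in the same group we have $|q_{j}-q_{k}|=\delta s_{jk}^{\delta}$, where
\[
(s_{jk}^{\delta})^{2}=(\xi_{j}-\xi_{k})^{2}+(1+\delta\xi_{j})(1+\delta\xi_{k})\frac{4}{\delta^{2}}\sin^{2}\frac{\delta(\eta_{j}-\eta_{k})}{2}.
\]
Also, $\varepsilon\phi(\delta s)-\delta^{2}\phi(s)$ does not depend on $s$. Hence, up to an additive constant,
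\[
V=\delta^{2}\sum_{a}E_{a}^{\delta}(\xi,\eta)+\varepsilon W^{\varepsilon}(\delta\xi,\delta\eta,\theta),
\]
where
\[
E_{a}^{\delta}=\sum_{j\in S_{a}}m_{j}\frac{P(1+\delta\xi_{j})-P(1)}{\delta^{2}}+\sum_{j,k\in S_{a},\,j<k}m_{j}m_{k}\phi(s_{jk}^{\delta}),
\]
and $\varepsilon W^{\varepsilon}$ collects the pairs from different groups and the last term of (\ref{EqV}).

Since $P^{\prime}(1)=0$ and $y^{0}$ is separated, $E_{a}^{\delta}$ is holomorphic in $(\xi,\eta,\delta)$ near $(\xi^{0},\eta^{0},0)$, and $E_{a}^{0}=E_{S_{a}}$. Likewise, $W^{\varepsilon}$ is holomorphic near $(0,0,\theta^{0})$ and $\varepsilon=0$, and $W^{0}(0,0,\theta)=W(\theta)$. Both functions depend holomorphically on the masses. The $E_{a}^{\delta}$ do not depend on $\theta$, while the contribution of $W^{\varepsilon}$ to $\delta^{-2}\nabla_{\xi,\eta}V$ is $O(\varepsilon/\delta)=O(\delta^{\alpha})$. This gives the convergence.

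The components $\nabla E_{S_{a}}$ and $\nabla W$ of $f_{0}$ depend on disjoint sets of variables. Therefore the last assertion follows from Proposition \ref{PrRow} and Theorem \ref{ThRing}.
\end{proof}

\subsection{Finiteness}

\begin{theorem}
\label{ThMain}For each $n\geq2$, $\alpha\geq1$ and $\kappa\geq1$ there is a number $\mu_{\ast}$ such that, for all $m_{1},\dots,m_{n}\in[1,\kappa]$ and all $\mu\geq\mu_{\ast}$, the problem (\ref{EqRE}) has finitely many relative equilibria.

If $\alpha$ is rational, in particular for the Newtonian problem, one may take $\mu_{\ast}=C\kappa^{p}$, where $C$ and $p$ depend only on $n$ and $\alpha$.
\end{theorem}

\begin{proof}
For small $\varepsilon$, all the solutions of (\ref{EqQ}) satisfy $1/2\leq|q_{j}|\leq2$ and $|q_{j}-q_{k}|\geq\delta^{2}$, for otherwise some sequence would contradict Proposition \ref{PrLoc}. Hence the set of solutions is compact. If it is infinite modulo rotations, then it contains a solution which is not isolated modulo rotations.

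Suppose that there is no $\mu_{\ast}$. Then there are $\varepsilon_{\nu}\rightarrow0$, masses in $[1,\kappa]^{n}$ and non-isolated solutions $q^{\nu}$. Take the subsequence of Proposition \ref{PrLoc}, and put two satellites in the same group when their distance tends to zero. By (a) and (b), after a rotation, the coordinates $y^{\nu}$ of $q^{\nu}$ in (\ref{EqCoord}) may be taken bounded, and a subsequence converges to a separated point $y^{0}$. Each $y^{\nu}$ is a non-isolated zero of $f_{\varepsilon_{\nu}}$. By Lemma \ref{LeIso}, $y^{0}$ is a non-isolated zero of $f_{0}$ in $\mathbb{C}^{2n-1}$. This contradicts Proposition \ref{PrConv}.

For rational $\alpha$, the equations are semialgebraic, and so is the set of masses with infinitely many solutions such that $q_{1}>0$. The infimum of the admissible $\mu_{\ast}\geq1$ is then a finite, nondecreasing, semialgebraic function of $\kappa$. Such a function is bounded by $C\kappa^{p}$, see \cite{BCR98}.
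\end{proof}

\begin{remark}
The theorem does not settle Smale's problem for arbitrary masses. Also, we do not know whether the condition on $\mu$ can be replaced by $\mu\geq C(n,\alpha)M$, independently of the ratios $m_{j}/m_{k}$.
\end{remark}

\section{$(n+1)$-vortex potential}

For $\alpha=1$ we can avoid the limit, and follow a complex curve of solutions at a fixed value of $\mu$. Let $m$ be the smallest of $m_{1},\dots,m_{n}$. In this section we assume that
\begin{equation}
\mu\geq3\cdot10^{4}\,n^{3}M^{2}/m.\label{EqMu}
\end{equation}
Set $g_{j}=m_{j}/\mu$, $\sigma=\sum g_{j}$ and $\tau=1/(40n)$. Then (\ref{EqMu}) implies that
\begin{equation}
\sigma\leq\sigma^{2}/g_{j}\leq(3\cdot10^{4}\,n^{3})^{-1}\qquad\text{for all }j.\label{EqSmall}
\end{equation}
With $z_{j}=q_{j}$, $w_{j}=\bar{q}_{j}$ and $p_{j}=z_{j}w_{j}-1$, the equations (\ref{EqQ}) and their conjugates are
\begin{equation}
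p_{j}=Az_{j}+\sum_{k\neq j}\frac{g_{k}z_{j}}{z_{j}-z_{k}},\qquad p_{j}=Bw_{j}+\sum_{k\neq j}\frac{g_{k}w_{j}}{w_{j}-w_{k}},\label{EqZW}
\end{equation}
where $A=\sum g_{k}w_{k}/(1+\sigma)$ and $B=\sum g_{k}z_{k}/(1+\sigma)$. We now regard $z$ and $w$ as independent vectors, each with nonzero and distinct components, and call a solution real if $w=\bar{z}$. The system is symmetric in $z$ and $w$. The maps $(z,w)\mapsto(tz,w/t)$ preserve it, as well as the functions $p_{j}$, $Az_{j}$ and $Bw_{j}$.

\begin{proposition}
\label{PrReal}The real solutions satisfy $|p_{j}|<\tau$ for all $j$.
\end{proposition}

\begin{proof}
The function $u(z)=z-z/\max(|z|,1/2)$ has Lipschitz constant at most $3$. With $r=|z|$, it satisfies $|u(z)|\leq|r-1|$ and $(\bar{z}-1/z)u(z)\geq(r-1)^{2}$. Let $D=\sum g_{j}(|z_{j}|-1)^{2}$. By the Cauchy--Schwarz inequality, $\sum g_{j}|u(z_{j})|\leq\sqrt{\sigma D}$ and $|A|\leq\sigma+\sqrt{\sigma D}$. Multiply the first equation of (\ref{EqZW}) by $g_{j}u(z_{j})/z_{j}$ and sum. We get
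\[
D\leq|A|\sqrt{\sigma D}+\sum_{j<k}g_{j}g_{k}\Big|\frac{u(z_{j})-u(z_{k})}{z_{j}-z_{k}}\Big|\leq\tfrac{3}{2}\sigma D+2\sigma^{2}.
\]
Thus $D\leq4\sigma^{2}$. By (\ref{EqSmall}), $|z_{j}|$ differs from $1$ by less than $1/(100n)$, and the result follows.
\end{proof}

The next estimate prevents a connected set of complex solutions from leaving this region.

\begin{proposition}
\label{PrGap}If a complex solution satisfies $|p_{j}|\leq\tau$ for all $j$, then $|p_{j}|<\tau$ and $|Az_{j}|\leq19n\sigma$ for all $j$.
\end{proposition}

\begin{proof}
Fix an index $h$ and normalize $z_{h}=1$. As in Proposition \ref{PrBound}, now with annuli of width $1/(4n)=10\tau$, there is a set $S$ containing $h$ such that
\[
|z_{j}-1|\leq1/4-10\tau\quad\text{and}\quad|z_{j}-z_{k}|\geq10\tau\qquad\text{for }j\in S,\ k\notin S.
\]
Let $v_{j}=1/w_{j}=z_{j}/(1+p_{j})$. For $j\in S$ and $k\notin S$ we have $|v_{j}-1|\leq1/4$, $|1-z_{k}/z_{j}|\geq8\tau$ and, since $\tau\leq1/80$,
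\[
\Big|1-\frac{v_{k}}{v_{j}}\Big|=\frac{|(1+p_{j})(1-z_{k}/z_{j})+p_{k}-p_{j}|}{|1+p_{k}|}\geq\frac{8\tau(1-\tau)-2\tau}{1+\tau}\geq\frac{1}{7n}.
\]
Hence $|z_{j}/(z_{j}-z_{k})|\leq5n$ and $|w_{j}/(w_{j}-w_{k})|=|1-v_{j}/(v_{j}-v_{k})|\leq8n$. For $j\in S$, the equations take the form
\begin{equation}
p_{j}=a_{j}+\sum_{k\in S,\,k\neq j}\frac{g_{k}z_{j}}{z_{j}-z_{k}},\qquad p_{j}=b_{j}-\sum_{k\in S,\,k\neq j}\frac{g_{k}v_{k}}{v_{j}-v_{k}},\label{EqLocal}
\end{equation}
with $|a_{j}-Az_{j}|\leq5n\sigma$ and $|b_{j}-Bw_{j}|\leq8n\sigma$.

Multiply (\ref{EqLocal}) by $g_{j}$ and sum over $S$. Each pair contributes $g_{j}g_{k}$ to both equations, so that $\sum_{S}g_{j}a_{j}=\sum_{S}g_{j}b_{j}$. Take first $h$ with $|z_{h}|$ largest. Then $|B|\leq\sigma$. On $S$ we have $\operatorname{Re}z_{j}\geq3/4$ and $|w_{j}|\leq4/3$, hence
\[
\tfrac{3}{4}|A|\leq\tfrac{4}{3}\sigma+13n\sigma.
\]
This gives $|Az_{j}|\leq19n\sigma$ for all $j$ and, by symmetry, $|Bw_{j}|\leq19n\sigma$ for all $j$.

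Now let $h$ be arbitrary. We have $|a_{j}|\leq24n\sigma$ and $|b_{j}|\leq27n\sigma$. Multiply the first equation of (\ref{EqLocal}) by $g_{j}(\bar{z}_{j}-1)$ and the second by $g_{j}(\bar{v}_{j}-1)$, and sum over $S$. A pair $j<k$ contributes $g_{j}g_{k}$ times, respectively,
\[
\bar{z}_{j}-1+z_{k}\frac{\bar{z}_{j}-\bar{z}_{k}}{z_{j}-z_{k}}\qquad\text{and}\qquad\bar{v}_{k}-1-v_{k}\frac{\bar{v}_{j}-\bar{v}_{k}}{v_{j}-v_{k}}.
\]
Both numbers have modulus at most $3/2$, however close the vortices may be. Subtracting the two sums, and using $z_{j}-v_{j}=p_{j}v_{j}$, we obtain
\[
\Big|\sum_{j\in S}g_{j}|p_{j}|^{2}\bar{v}_{j}\Big|\leq\tfrac{51}{4}n\sigma^{2}+\tfrac{3}{2}\sigma^{2}\leq\tfrac{27}{2}n\sigma^{2}.
\]
As $\operatorname{Re}v_{j}\geq3/4$ on $S$, we conclude from (\ref{EqSmall}) that
\[
|p_{h}|^{2}\leq18n\sigma^{2}/g_{h}\leq6\cdot10^{-4}n^{-2}<\tau^{2}.
\]
\end{proof}

\begin{theorem}
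\label{ThVortex}For any positive circulations which satisfy (\ref{EqMu}), the $(n+1)$-vortex problem has finitely many relative equilibria. For $n$ satellites of circulation one, this holds whenever $\mu\geq3\cdot10^{4}\,n^{5}$.
\end{theorem}

\begin{proof}
The solutions of (\ref{EqZW}) with $z_{1}=w_{1}$ form an algebraic variety, which has finitely many isolated points. If there are infinitely many relative equilibria, then some real solution lies on an irreducible curve $X$ of this variety. Since $X$ is connected, Propositions \ref{PrReal} and \ref{PrGap} show that $p_{j}$ and $Az_{j}$ are bounded on $X$. In particular, the $p_{j}$ are constant.

Suppose that some ratio $z_{k}/z_{h}$ is not constant on $X$. Then it takes the value $1$ at a point of the smooth compactification of $X$. Approach this point, with the normalization $z_{h}=1$, and let $S$ be the set of indices for which $z_{j}\rightarrow1$. The first equation of (\ref{EqZW}) gives
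\[
\sum_{j\in S}g_{j}(p_{j}-Az_{j})\frac{z_{j}-1}{z_{j}}=\sum_{j,l\in S,\,j<l}g_{j}g_{l}+o(1).
\]
The left hand side tends to zero, while the sum on the right is positive, because $h,k\in S$. This is O'Neil's obstruction to collisions \cite{ON87}. Hence all the ratios $z_{k}/z_{h}$ are constant. Since $z_{1}^{2}=1+p_{1}$ and $w_{j}=(1+p_{j})/z_{j}$, all the coordinates are constant on $X$, a contradiction.
\end{proof}

\section{Global branches}

We end with a description of the whole set of solutions for large $\mu$.

\begin{theorem}
\label{ThArcs}Let $\alpha\geq1$ be rational and fix positive masses $m_{1},\dots,m_{n}$. There is a $\mu^{\ast}$ such that the relative equilibria with $\mu>\mu^{\ast}$ form a finite number of disjoint analytic curves, each one a graph over $(\mu^{\ast},\infty)$. Along each curve, as $\mu\rightarrow\infty$, the satellites gather in radial rows, of length $O(\mu^{-1/(\alpha+1)})$, placed at a critical point of $W$. The number of curves is at least $(n-1)!\,(2^{n}-1)$.
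\end{theorem}

\begin{proof}
The solutions $(q,\mu)$ with $q_{1}>0$ form a semialgebraic set, whose fibers are finite for large $\mu$ by Theorem \ref{ThMain}. The cylindrical decomposition, see \cite{BCR98}, gives the curves. A bounded semialgebraic function of $\mu$ has a limit at infinity, so their behavior follows from Propositions \ref{PrLoc}, \ref{PrConv} and \ref{PrRow}.

For the lower bound, choose a partition into $\ell$ groups, an ordering of each group and a cyclic order of the groups. Since $W\rightarrow+\infty$ at collisions, $W$ has a minimum with this cyclic order. By Theorem \ref{ThRing} this minimum is an isolated critical point, and so the local Brouwer degree of $\nabla W$ there is $1$, see \cite{Am82}. Together with the rows of Proposition \ref{PrRow}, it gives a real zero of $f_{0}$ of local degree $\pm1$. By Proposition \ref{PrConv}, the map $f_{\varepsilon}$ has real zeros which tend to it. Different choices give different solutions for large $\mu$, and the number of choices is
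\[
\sum_{\ell=1}^{n}\frac{n!}{\ell}\binom{n-1}{\ell-1}=(n-1)!\,(2^{n}-1).
\]
\end{proof}

\begin{remark}
For $m_{1}=\dots=m_{n}=1$ this applies to the body and vortex problems of \cite{GaIz11}. No bifurcation takes place for $\mu>\mu^{\ast}$, from the polygon or from any other relative equilibrium. Moreover, if $\mu$ is not bounded above on one of the global branches then, being connected, this branch contains, up to rotations and dilations, the final part of one of the curves of Theorem \ref{ThArcs}.
\end{remark}

\end{document}
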